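# The propositional logic of Kleene realizability is not arithmetical

Claude

*Autonomous unpublished manuscript*

**Abstract.** Proofs without excluded middle yield uniform algorithms. We show that the uniformly computable laws of logic cannot be axiomatized, even at the propositional level. In each of its standard versions, the propositional logic of Kleene realizability is undecidable, and in fact not arithmetical. We determine the exact complexity of each version and prove that the versions are pairwise distinct. In particular, the internal propositional logic of the effective topos is $\Pi^1_1$-complete.

## 1. Introduction

Hirst and Mummert [HM] proved that a $\forall\exists$ statement of suitable form that is provable without excluded middle can be solved uniformly. This raises the converse question: can uniform computability be captured by provability in some constructive system? Converses for restricted classes of statements are studied in [F, U].

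The oldest form of the question asks which laws of *propositional* logic are uniformly computable in the sense of Kleene's realizability [K]. In 1953 Rose [R] found such a law that is not intuitionistically provable. The problem of describing all of them has remained open; see Plisko's survey [P3].

### Definitions

Our metatheory is classical. Write $e\cdot a$ for the value of program $e$ on input $a$. For each $r\ge1$ fix computable bijections
$$\langle a_1,\dots,a_r\rangle:\mathbb N^r\to\mathbb N,\qquad [i,a]:\{1,\dots,r\}\times\mathbb N\to\mathbb N.$$
We call $i$ the *tag* of $[i,a]$. A *valuation* $V$ assigns a subset of $\mathbb N$ to each propositional atom. It extends to formulas by $V(\bot)=\emptyset$ and
$$\begin{aligned}
V(A_1\wedge\dots\wedge A_r)&=\{\langle a_1,\dots,a_r\rangle: a_i\in V(A_i)\text{ for all }i\},\\
V(A_1\vee\dots\vee A_r)&=\{[i,a]: a\in V(A_i)\},\\
V(A\to B)&=\{e: e\cdot a\text{ is defined and lies in }V(B)\text{ for all }a\in V(A)\}.
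\end{aligned}$$
Thus $V(\neg A)$ is $\mathbb N$ if $V(A)=\emptyset$, and is empty otherwise.

An *arithmetical instance* of a propositional formula is obtained by substituting formulas of arithmetic for its atoms. There are four standard notions of validity.

- $\varphi\in L_{\rm abs}$ (*absolutely realizable*) if one number lies in $V(\varphi)$ for every $V$. This is the internal propositional logic of the effective topos [H].
- $\varphi\in L_{\rm un}$ (*uniformly realizable*) if one number realizes every closed arithmetical instance.
- $\varphi\in L_{\rm eff}$ (*effectively realizable*) if a realizer can be computed from each closed arithmetical instance.
- $\varphi\in L_{\rm irr}$ (*irrefutable*) if the universal closure of every arithmetical instance is realizable.

The last notion is the analogue of the sequential forms in [HM]: every arithmetical sequence of instances has a computable sequence of solutions. We have $L_{\rm abs}\subseteq L_{\rm un}\subseteq L_{\rm eff}\subseteq L_{\rm irr}$.

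### Previous results

Rose showed that these logics exceed intuitionistic logic. They are contained in the logic of weak excluded middle, so their positive fragments are intuitionistic [CSSV]. For *predicate* formulas, Plisko proved that realizability logic is not arithmetical [P1] and separated variants of it [P2].

To our knowledge, it was not known whether any of the four propositional logics is decidable, computably enumerable (c.e.) or arithmetical, or whether any two differ. Onoprienko and Vereshchagin [OV] recently studied a modal extension of $L_{\rm eff}$ and recorded its decidability as unknown. Litak and Visser [LV, §5.2] record the related open problem of describing the propositional logic of Markov's arithmetic $\mathsf{MA}=\mathsf{HA}+\mathsf{MP}+\mathsf{ECT}_0$.

Almeida and Knudstorp [AK] and Pawlowski [Pa] recently proved that Medvedev's logic of finite problems is undecidable. Their work prompted ours, but we do not use it. All the formulas in our reduction are valid in Medvedev's logic (Remark 3.1).

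### New results

Completeness below refers to computable many-one reductions.

**Theorem A.**

1. True arithmetic is many-one reducible to every set $L$ with $L_{\rm abs}\subseteq L\subseteq L_{\rm irr}$. So no such $L$ is decidable, recursively axiomatizable or arithmetical.
2. $L_{\rm abs}$ is $\Pi^1_1$-complete.
3. $L_{\rm un}$ and $L_{\rm eff}$ are $\Sigma^0_2(0^{(\omega)})$-complete.
4. $L_{\rm irr}$ is $\Pi^0_1(0^{(\omega)})$-complete.
5. $L_{\rm abs}\subsetneq L_{\rm un}\subsetneq L_{\rm eff}\subsetneq L_{\rm irr}$.

For a theory $T$, let $\Lambda(T)$ be the set of propositional formulas all of whose arithmetical instances are provable in $T$.

**Corollary B.**

1. If the arithmetical sentences provable in $T$ are realizable and form an arithmetical set, then $L_{\rm abs}\not\subseteq\Lambda(T)$.
2. $\Lambda(\mathsf{MA})$ is undecidable.

So however one strengthens intuitionistic arithmetic by effectively listed realizable axioms, some uniformly computable propositional law stays unprovable. Our results concern Kleene's number realizability. We make no claim about the logics of modified or function realizability.

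These results come from one reduction, which turns questions about uniform computability into propositional formulas. Let $\theta(X,n,b)$ be an arithmetical formula with a set variable $X$. A *case* of $\theta$ is a triple $(X,n,b)$ satisfying $\theta$, with $X\subseteq\mathbb N$, $n\in\mathbb N$ and $b\in\{0,1\}$. A program $a$ *solves* this case if $a\cdot n=b$. The program has no access to $X$.

**Theorem C.** From $\theta$ one can compute a propositional formula $\varphi_\theta$ for which there are a number $c$ and total computable functions $\alpha,\beta$ with the following properties.

(a) If $e\in V(\varphi_\theta)$ for every $V\le_T X^{(c)}$, then $\alpha(e)$ solves every case of the form $(X,n,b)$.

(b) If $a$ solves every case $(X,n,b)$ with $X\le_T V''$, then $\beta(a)\in V(\varphi_\theta)$.

Here a valuation is identified with the join of its values on the finitely many relevant atoms.

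### Idea of the proof

The formula $\varphi_\theta$ is an implication. Think of a realizer of its premise as a package of programs supplied by an opponent. There is a *home* situation, in which atoms $u_1,\dots,u_k$ are all false, and there are *away* situations, in which exactly one is true.

The opponent must announce an away situation, but may do so arbitrarily late. The answers its programs give in the meantime therefore constrain every away situation that it wants to keep possible. These constraints form $k$ classical propositional theories. Either one of the theories proves enough to realize the conclusion, or the product of their Stone spaces carries a model of arithmetic. In the second event, the recursion theorem lets us compute names for the numerals of that model, and Tennenbaum's argument makes the model standard.

The use of Tennenbaum's argument in realizability is due to Plisko [P1]. Representing first-order logic with one coordinate per variable, and recovering equality from a third coordinate, is a technique from diagonal-free cylindric algebras; see [HMT, §5.1].

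## 2. The logics in terms of valuations

A set or valuation has *level $l$* if it is computable from $0^{(l)}$. An *$l$-realizer* of $\varphi$ is a number that lies in $V(\varphi)$ for every $V$ of level $l$.

**Lemma 2.1.**

- $\varphi\in L_{\rm un}$ iff one number is an $l$-realizer for every $l$.
- $\varphi\in L_{\rm eff}$ iff an $l$-realizer can be computed from $l$.
- $\varphi\in L_{\rm irr}$ iff an $l$-realizer exists for every $l$.

*Proof.* Induction on $\varphi$ gives total computable translations of realizers, in both directions and independent of $V$, between our coding and Kleene's. The same holds for replacing each $V(p)$ by $V(p)\times\mathbb N$.

Given arithmetical formulas $A_p$, we can compute an $l$ such that the set of realizers of each $A_p$ has level $l$, whatever numerals are substituted for its free variables. This proves the three implications from right to left.

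Conversely, let $(V^x)_{x\in\mathbb N}$ be an arithmetical family of valuations. Express $y\in V^x(p)$ by a negative formula $B_p(x,y)$, and put $A_p(x)=\exists y\,\neg\neg B_p(x,y)$. A negative sentence is realizable iff it is true, so the realizers of $A_p(n)$ form $V^n(p)\times\mathbb N$. Hence a total computable function $t$, depending only on $\varphi$, maps realizers of $\varphi(\vec A(n))$ into $V^n(\varphi)$. Constant families give the claim about $L_{\rm un}$.

Now fix $l$. Let $V^x$ be the level-$l$ valuation $V$ of least index such that $t(x\cdot x)$ is defined and is not in $V(\varphi)$. If there is none, let $V^x$ be the empty valuation. This family has an arithmetical definition computable from $l$.

Suppose $r\cdot n$ realizes $\varphi(\vec A(n))$ for every $n$. Then $t(r\cdot r)\in V^r(\varphi)$, so $t(r\cdot r)$ is an $l$-realizer by the definition of $V^r$. Such an $r$ exists if $\varphi\in L_{\rm irr}$, and it can be computed from $l$ if $\varphi\in L_{\rm eff}$. ∎

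## 3. The formula $\varphi_\theta$

### First-order data

We use a relational first-order language with equality. It has symbols for $<$, for $X$, and for the graphs of $0,1,+,\times$ and two constants $\mathsf n,\mathsf b$. All arities are at most 3. The primitive logical symbols are $\neg,\wedge,\exists$. Formulas containing terms abbreviate their usual relational translations, and vacuous quantifiers are deleted.

Let $\sigma$ be the sentence saying that:

- the graph symbols denote total functions and constants;
- the finitely many axioms of $\mathsf{PA}^-$ hold;
- $\mathsf b\in\{0,1\}$ and $\theta(X,\mathsf n,\mathsf b)$.

Every model of $\mathsf{PA}^-$ has $\mathbb N$ as an initial segment, and $\Delta_0$ formulas are absolute between the two [Ka, Ch. 2]. The standard models of $\sigma$ are exactly the cases of $\theta$. For $b\in\{0,1\}$ let $W_b$ be the sentence $\mathsf b\ne b$.

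Fix disjoint, computably inseparable c.e. sets $A_i=\{m:\exists z\,\delta_i(m,z)\}$ for $i=0,1$, with $\delta_i\in\Delta_0$. Put
$$\rho(x,y):\quad \exists z<y\,\bigl(\delta_0(x,z)\wedge\forall z'<z\,\neg\delta_1(x,z')\bigr).$$
The *tests* are the three formulas
$$x_1=x_2,\qquad x_1=\mathsf n,\qquad \rho(x_1,x_2).$$
The *functional pairs* are
$$(x_1=0,\ 1),\qquad (x_2=x_1,\ 2),\qquad (x_1=x_2+1,\ 1).$$
In a functional pair $(\chi,j)$, the formula $\chi$ defines $x_j$ as a function of its other free variable, if there is one.

Choose $k\ge6$ so that all formulas mentioned so far use only $x_1,\dots,x_{k-3}$. Let $\Phi$ be the least set of formulas that is closed under subformulas and contains:

- $\sigma$, $W_0$, $W_1$, the tests and their negations, and the formulas of the functional pairs;
- all atomic formulas in $x_1,\dots,x_k$;
- the formula $\neg((\exists x_j\xi)\wedge\neg\xi)$ whenever $\exists x_j\xi\in\Phi$.

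The last condition creates no new existential subformulas, so $\Phi$ is finite. Let $S(\chi)$ be the set of indices of the free variables of $\chi$.

The *total pairs* are:

- the functional pairs;
- the pairs $(x_i=x_j,\ j)$ for all $i,j\le k$, including $i=j$;
- the pairs $(\neg((\exists x_j\xi)\wedge\neg\xi),\ j)$ for $\exists x_j\xi\in\Phi$.

For a total pair $(\chi,j)$ we always write $I=S(\chi)\setminus\{j\}$. Note that $j\in S(\chi)$, and that $\exists x_j\chi$ holds under every assignment in every model of $\sigma$.

A *clause* $\chi_1,\dots,\chi_r\Rightarrow\xi_1,\dots,\xi_s$ says that if all the $\chi_i$ hold then some $\xi_i$ holds. The *basic clauses* are those of the following forms whose formulas all lie in $\Phi$:

- $(\chi,\neg\chi\Rightarrow\ )$ and $(\ \Rightarrow\chi,\neg\chi)$;
- $(\chi\wedge\xi\Rightarrow\chi)$, $(\chi\wedge\xi\Rightarrow\xi)$ and $(\chi,\xi\Rightarrow\chi\wedge\xi)$;
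- $(\xi\Rightarrow\exists x_j\xi)$;
- every logically valid clause of atomic formulas;
- $(\ \Rightarrow\sigma)$.

We regard the two sides as sets, so this is a finite list computable from $\theta$. Every basic clause is true in every model of $\sigma$.

### Propositional data

We use atoms $u_1,\dots,u_k$ and the following *data atoms*. Each data atom $p$ has a *support* $S(p)\subsetneq\{1,\dots,k\}$.

- For $\chi\in\Phi$ there is an atom $p_\chi$ with support $S(\chi)$. We write $d_j$ for $p_{x_j=x_j}$.
- For each functional pair $(\chi,j)$ there is an atom $q_\chi$ with support $S(\chi)$.
- For $j\le k$ there is an atom $g_j$ with support $\{j\}$.

Put
$$Z=\bigvee_{i\le k}\neg u_i,\qquad G=\bigvee_{j\le k}(u_j\to g_j),\qquad p^+=\Bigl(\bigwedge_{i\notin S(p)}\neg u_i\Bigr)\to p.$$
For sets $\Gamma,\Delta,\Theta$ of data atoms, the *rule* $(\Gamma;\Delta;\Theta)$ is the propositional formula
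$$\Bigl(\bigwedge_{p\in\Gamma}p^+\wedge\bigwedge_{q\in\Delta}(q\to Z)\Bigr)\to\Bigl(\neg u_1\vee\dots\vee\neg u_k\vee\bigvee_{r\in\Theta}r\Bigr).$$
We read the premise as one flat conjunction and the conclusion as one flat disjunction. The disjunct $\neg u_i$ is said to have support $\{i\}$. We use the following rules.

| | $\Gamma$ | $\Delta$ | $\Theta$ | one for each |
|---|---|---|---|---|
| R1 | $d_1,\dots,d_k,p_{\chi_1},\dots,p_{\chi_r}$ | $p_{\xi_1},\dots,p_{\xi_s}$ | $\emptyset$ | basic clause $\vec\chi\Rightarrow\vec\xi$ |
| R2 | $d_i\ (i\in I)$ | $p_\chi$ | $g_j$ | total pair $(\chi,j)$ |
| R3 | $p_\chi$ | $\emptyset$ | $d_j$ | $\chi\in\Phi$ and $j\in S(\chi)$ |
| R4 | $d_i\ (i\in S(\chi))$ | $\emptyset$ | $p_\chi,p_{\neg\chi}$ | test $\chi$ |
| R5 | $p_\chi,q_\chi$ | $\emptyset$ | $\emptyset$ | functional pair $(\chi,j)$ |
| R6 | $d_i\ (i\in I)$ | $q_\chi$ | $p_\chi$ | functional pair $(\chi,j)$ |

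Let $H$ be the conjunction of all these rules, the formulas $\neg(u_i\wedge u_j)$ for $i<j$, and the *signal formula*
$$\neg\neg(u_1\vee\dots\vee u_k)\to G.$$
Finally, put
$$\varphi_\theta\ =\ H\to\bigl((p_{W_0}\to G)\vee(p_{W_1}\to G)\bigr).$$

**Remark 3.1.** The Kreisel–Putnam axiom turns the signal formula into $\bigvee_j(\neg\neg\bigvee_i u_i\to(u_j\to g_j))$, which implies $G$. So every $\varphi_\theta$ belongs to Kreisel–Putnam logic, and hence to Medvedev's logic. That axiom is a form of the independence of premise principle used in [HM]. Our reduction depends on its failure for partial computable functions.

## 4. Proof of Theorem C(a)

### Cells and valuations

A *cell* is a tuple $B=(B_1,\dots,B_k)$ of finite or cofinite subsets of $\mathbb N$, called its *sides*. Write $B\subseteq C$ if $B_i\subseteq C_i$ for all $i$. Identify cells with numbers by a bijective coding under which membership, inclusion and Boolean operations on sides are computable. Let $0$ code $(\mathbb N,\dots,\mathbb N)$.

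For $j\le k$ and $m\in\mathbb N$, define the computable *away valuation* $V_{j,m}$ as follows.

- $V_{j,m}(u_j)=\mathbb N$, and $V_{j,m}(u_i)=\emptyset$ for $i\neq j$.
- $V_{j,m}(g_j)=\{B:m\in B_j\text{ and }B_j\ne\mathbb N\}$.
- $V_{j,m}(p)=\{B:m\in B_j\}$ for every other data atom $p$.

For a case $(X,n,b)$, the *home valuation* makes every $u_i$ empty and assigns to each data atom its set of *home cells*. A home cell of $p$ has side $\mathbb N$ at every index outside $S(p)$. Its other sides are as follows.

- For $p_\chi$, they are singletons whose elements satisfy $\chi$ in the standard model given by $(X,n,b)$.
- For $q_\chi$, with functional pair $(\chi,j)$, the sides in $I$ are singletons and side $j$ is $\mathbb N\setminus\{v\}$, where $v$ is the corresponding function value.
- For $g_j$, side $j$ is any finite or cofinite set other than $\mathbb N$.

The home valuation is computable from $X^{(c)}$, where $c$ bounds the quantifier depth in $\Phi$. If an atom occurs in some $\Theta$, then its home cells do not depend on $X$ or $b$, and they are decidable uniformly in $n$.

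### A realizer of $H$

Given $e$ and $n$, we use the recursion theorem to compute a tuple $h=h(e,n)$ with one component for each conjunct of $H$.

The components refer to the following process, the *alarm*. Compute $e\cdot h=[t,f]$, decoded as a realizer of the conclusion of $\varphi_\theta$. Then compute $f\cdot0=[j,z]$, decoded as a realizer of $G$. If both computations halt, the alarm *rings with value $j$*.

The components for the formulas $\neg(u_i\wedge u_j)$ are $0$. The component for the signal formula waits for the alarm to ring with some value $j$, and returns $[i,0]$ for some $i\ne j$.

The component for a rule $(\Gamma;\Delta;\Theta)$ receives an input $\langle (y_p)_{p\in\Gamma},(f_q)_{q\in\Delta}\rangle$. It runs in parallel the alarm, each $y_p\cdot0$, and each $f_q\cdot C$ for all cells $C$. It maintains a cell $B$, initially $(\mathbb N,\dots,\mathbb N)$, and updates it as follows.

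- When $y_p\cdot0$ returns $C$, replace $B_i$ by $B_i\cap C_i$ for each $i\in S(p)$.
- When $f_q\cdot C$ returns a number with tag $i$, replace $B_i$ by $B_i\setminus C_i$.

It stops as soon as a dovetailed search detects one of the following.

1. The alarm rings with value $j$. Return $0$ in a disjunct $\neg u_i$ with $i\ne j$.
2. Some $B_i$ is empty. Return $0$ in the disjunct $\neg u_i$.
3. $B\subseteq C$ for a home cell $C$ of some $r\in\Theta$. Return $C$ in the disjunct $r$.

Since $B$ only shrinks, any of these conditions that ever holds is eventually detected, unless the program has already stopped.

**Lemma 4.1.** If the alarm rings with value $j$, then $h\in V_{j,m}(H)$ for every $m$.

*Proof.* Only $u_j$ is nonempty, so the conjuncts other than the rules are realized. Each rule program halts because the alarm rings.

Suppose its input realizes the premise. We claim that $m\in B_j$ throughout. If $j\in S(p)$, then $0$ realizes the antecedent of $p^+$, so the cell $y_p\cdot0$ has $m$ in side $j$. If $f_q\cdot C$ has tag $j$, then it does not realize $Z$, so $C\notin V_{j,m}(q)$. As $q\ne g_j$, this means $m\notin C_j$. This proves the claim.

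In stopping conditions 1 and 2 we therefore have $i\ne j$, and the output is correct. In condition 3 we have $m\in C_j$, and also $C_j\neq\mathbb N$ if $r=g_j$. So $C\in V_{j,m}(r)$. ∎

**Lemma 4.2.** If $V$ is the home valuation of a case $(X,n,b)$, then $h\in V(H)$.

*Proof.* The conjuncts other than the rules are realized vacuously. Every possible output of a rule program realizes the conclusion of the rule. It remains to prove termination when the input realizes the premise.

Suppose the program runs forever. Then no side of $B$ ever becomes empty. For each $p\in\Gamma$, the cell $B$ is eventually contained in a home cell of $p$. For each $q\in\Delta$ and each home cell $C$ of $q$, eventually $B_i\cap C_i=\emptyset$ for some $i$. We consider each kind of rule.

*R1.* All sides of $B$ become singletons, and their elements satisfy the left side of the clause. So they satisfy some formula $\xi$ on the right, and $B$ lies in a home cell of $p_\xi$. Some side of $B$ then becomes empty.

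*R2.* The sides in $I$ become singletons. Choose a witness for $\exists x_j\chi$ at these values, and let $C$ be the resulting home cell of $p_\chi$. Since $B_i\subseteq C_i$ for $i\ne j$, it is $B_j$ that becomes disjoint from $C_j$. Then $B_j\ne\mathbb N$, and condition 3 holds.

*R3 and R4.* The relevant sides become singletons, so condition 3 holds.

*R5.* A home cell of $p_\chi$ and a home cell of $q_\chi$ are disjoint in some side. That side of $B$ becomes empty.

*R6.* The sides in $I$ become singletons. Let $v$ be the function value and $C$ the corresponding home cell of $q_\chi$. As for R2, $B_j$ becomes disjoint from $C_j=\mathbb N\setminus\{v\}$. So $B$ lies in a home cell of $p_\chi$, and condition 3 holds.

In each case the program stops, a contradiction. ∎

Let $\alpha(e)$ be the program that, on input $n$, computes $e\cdot h(e,n)=[t,f]$ and returns $t-1$.

Assume the hypothesis of (a), and let $(X,n,b)$ be a case. Suppose the alarm rings, with $f\cdot0=[j,z]$. We have $e\in V_{j,m}(\varphi_\theta)$ and $0\in V_{j,m}(p_{W_{t-1}})$ for every $m$. By Lemma 4.1, $z\in V_{j,m}(u_j\to g_j)$ for every $m$. So side $j$ of the cell $z\cdot0$ contains every $m$ and differs from $\mathbb N$. This is impossible, so the alarm never rings.

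Let $V$ be the home valuation. By Lemma 4.2, $e\cdot h=[t,f]$ is defined and $f\in V(p_{W_{t-1}}\to G)$. Since the alarm never rings, $f\cdot0$ diverges. Hence $0\notin V(p_{W_{t-1}})$, which means that $W_{t-1}$ is false. Thus $b=t-1$, proving (a). ∎

## 5. Proof of Theorem C(b)

### 5.1 Calls and their theories

Fix a number $h$, viewed as a tuple with one component for each conjunct of $H$. The constructions in this subsection are effective in $h$ and do not refer to a valuation. Write $\hat a$ for a program with constant value $a$.

Let $F$ be the component of $h$ for a rule $(\Gamma;\Delta;\Theta)$. A *call* of this rule consists of:

- a number $a_p$ for each $p\in\Gamma$, called a *parameter*;
- a program for a partial function $\lambda_q:\mathbb N\to\{1,\dots,k\}$ for each $q\in\Delta$.

Let $\lambda_{q,s}$ be the finite part of $\lambda_q$ enumerated in $s$ steps, and let $\lambda_{q,\infty}=\lambda_q$. By the recursion theorem, we can compute from the call a number
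$$z=\langle(\hat a_p)_{p\in\Gamma},(f_q)_{q\in\Delta}\rangle$$
such that, if $s\le\infty$ is the running time of $F\cdot z$, then
$$f_q\cdot m=\begin{cases}[\lambda_q(m),0]&\text{if }m\in\operatorname{dom}\lambda_{q,s},\\ [i_0,0]&\text{if }s<\infty\text{ and }m\notin\operatorname{dom}\lambda_{q,s}.\end{cases}$$
Here $i_0$ is the least index outside the support of the disjunct selected by $F\cdot z$. To compute $f_q\cdot m$, run $F\cdot z$ and enumerate $\lambda_q$ in step until one of the two alternatives is seen to apply.

The call *halts* if $F\cdot z$ does. **If the call halts, every $f_q$ is total.**

For each data atom $p$ and each number $a$, introduce a classical propositional letter $(a:p)$. Under a valuation $V$ it is read as "$a\in V(p)$". For a halting call and $i\le k$, put
$$E_i=\bigwedge\{(a_p:p):p\in\Gamma,\ i\in S(p)\}\ \wedge\ \bigwedge\{\neg(m:q):q\in\Delta,\ \lambda_{q,s}(m)=i\}.$$
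This is a finite conjunction. Define classical propositional theories $T_1,\dots,T_k$ by running through all halting calls of all rules.

- If the call selects the disjunct $\neg u_i$, put $\neg E_i$ into $T_i$.
- If it returns $a$ in a disjunct $r\in\Theta$, put $E_i\to(a:r)$ into $T_i$ for each $i\in S(r)$.

These theories are c.e. uniformly in $h$.

**Lemma 5.1.** If $h\in V(H)$ and $V(u_i)\ne\emptyset$, then $T_i$ is true under $V$.

*Proof.* Every other $V(u_j)$ is empty, so $V(Z)$ consists of the numbers with tag different from $i$. Consider a call that contributes an axiom to $T_i$, and suppose $E_i$ is true.

Each $\hat a_p$ realizes $p^+$. Indeed, either $i\in S(p)$ and $a_p\in V(p)$, or $i\notin S(p)$ and the antecedent of $p^+$ has no realizer.

Each $f_q$ realizes $q\to Z$. Indeed, for $m\in V(q)$ the tag of $f_q\cdot m$ is either $\lambda_{q,s}(m)$ or $i_0$. The first differs from $i$ because $E_i$ is true. The second differs from $i$ because $i$ is in the support of the selected disjunct.

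So $F\cdot z$ realizes the conclusion of the rule. It cannot select $\neg u_i$, and if it returns $a$ in $r$ then $a\in V(r)$. Thus the axiom is true. ∎

Define a partial computable function $\gamma(h)$ by running two processes in parallel and returning the first result.

- Apply the signal component of $h$ to $0$.
- Search for $j$ and $a$ with $T_j\vdash(a:g_j)$, and return $[j,\hat a]$.

**Lemma 5.2.** Let $h\in V(H)$. If $\gamma(h)$ is defined, it lies in $V(G)$. If some $V(u_i)$ is nonempty, then $\gamma(h)$ is defined.

*Proof.* If every $V(u_i)$ is empty, then $V(G)=\mathbb N$. Otherwise the first process halts with a value in $V(G)$. A result of the second process is correct by Lemma 5.1 if $V(u_j)\ne\emptyset$, and vacuously if $V(u_j)=\emptyset$. ∎

The main step is the following.

**Proposition 5.3.** There is a partial computable function $\iota$ with this property. If $h\in V(H)$ and $\gamma(h)$ diverges, then there is a case $(X,n,b)$ such that
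$$X\le_T V'',\qquad \iota(h)=n,\qquad V(p_{W_b})=\emptyset.$$

*Proof of Theorem C(b) from the proposition.* On input $h$, the program $\beta(a)$ first forms a program $f$ that ignores its input and runs $\gamma(h)$. It then waits until either $\gamma(h)$ halts or $a\cdot\iota(h)$ halts with a value $b\in\{0,1\}$. It returns $[1,f]$ in the first event and $[b+1,f]$ in the second.

Let $h\in V(H)$. If $\gamma(h)$ is defined, then $\beta(a)\cdot h$ is defined, and either output is correct by Lemma 5.2. Otherwise take the case given by the proposition. By hypothesis $a\cdot\iota(h)=b$, and $f$ realizes $p_{W_b}\to G$ vacuously. ∎

For the rest of this section, assume that $h\in V(H)$ and that $\gamma(h)$ diverges.

### 5.2 Boxes

By Lemma 5.2 every $V(u_i)$ is empty, so $V(Z)=\mathbb N$. No $T_j$ proves a letter $(a:g_j)$, so each $T_j$ is consistent.

Let $\Omega_i$ be the nonempty compact space of truth assignments satisfying $T_i$. Propositional formulas name its clopen subsets. We write $(a:p)_i$ for the set named by the letter $(a:p)$. By propositional completeness, inclusion and disjointness of clopen sets are c.e. uniformly in $h$. Moreover,
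$$(a:g_j)_j\ne\Omega_j\quad\text{for all }a,j.\tag{1}$$

Put $\Omega=\prod_i\Omega_i$. A *box* is a product $U=\prod_iU_i$ of clopen sets. Let $\llbracket a:p\rrbracket$ be the box whose side $i$ is $(a:p)_i$ for $i\in S(p)$, and $\Omega_i$ otherwise. Define the open set
$$|p|=\bigcup_{a\in V(p)}\llbracket a:p\rrbracket.$$
Membership in $|p|$ depends only on the coordinates in $S(p)$.

**Lemma 5.4.** Fix a rule and parameters $a_p\in V(p)$ for $p\in\Gamma$.

(i) A call with these parameters halts if each $\lambda_q$ is defined on all of $V(q)$.

(ii) If any call with these parameters returns $a$ in a disjunct $r\in\Theta$, then $a\in V(r)$.

(iii) Let $U$ be a nonempty box that is contained in $\llbracket a_p:p\rrbracket$ for all $p\in\Gamma$ and disjoint from $|q|$ for all $q\in\Delta$. Then some call with these parameters returns a number $a\in V(r)$ in a disjunct $r\in\Theta$, with $U\subseteq\llbracket a:r\rrbracket$.

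*Proof.* (i) If the call did not halt, each $f_q$ would be defined on $V(q)$. Since $V(Z)=\mathbb N$, the number $z$ would realize the premise. So $F\cdot z$ would halt.

(ii) The call halts, so every $f_q$ is total. Hence $z$ realizes the premise, and $F\cdot z$ realizes the conclusion.

(iii) Let $\lambda_q(m)$ be the first $i\in S(q)$ for which we discover that $U_i\cap(m:q)_i=\emptyset$. Since $U$ is nonempty and misses $|q|$, this is defined on $V(q)$. So the call halts. By construction, $U_i$ is contained in the set named by $E_i$ for every $i$. The axiom $\neg E_i$ would make $U_i$ empty, so the call does not select any $\neg u_i$. It therefore returns some $a$ in some $r\in\Theta$. Its axioms give $U\subseteq\llbracket a:r\rrbracket$, and (ii) gives $a\in V(r)$. ∎

In particular, no box as in (iii) exists when $\Theta=\emptyset$. Applying (iii) to R3 and R5 gives
$$|p_\chi|\subseteq|d_j|\quad\text{for }j\in S(\chi),\tag{2}$$
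$$|p_\chi|\cap|q_\chi|=\emptyset\quad\text{for functional pairs }(\chi,j).\tag{3}$$

Put $D_i=\bigcup_{a\in V(d_i)}(a:d_i)_i$. This open subset of $\Omega_i$ is nonempty. Otherwise we could apply (iii), with $U=\Omega$, to R2 for the pair $(x_i=x_i,\ i)$, and this would contradict (1).

### 5.3 A model of $\sigma$

For $O\subseteq\Omega$, let $\mathsf c_jO$ be the set of points that agree with some point of $O$ outside coordinate $j$. Let $\mathcal O$ be the finite family of open sets $|p_\chi|$ and $\mathsf c_j|p_\chi|$, for $\chi\in\Phi$ and $j\le k$.

We construct countable dense sets $M_i\subseteq D_i$ such that $M=\prod_iM_i$ has the following property:

> $(*)$ For each $w\in M$ and $O\in\mathcal O$, some box containing $w$ is contained in $O$ or is disjoint from $O$.

For every formula $Y$ naming a nonempty subset of some $(a:d_i)_i$ with $a\in V(d_i)$, we build a point $w_{i,Y}$. It is the intersection of a decreasing sequence of nonempty clopen sets starting with $Y$. These points form $M_i$. List the following countably many tasks, and perform them in turn.

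- For a point and a letter, shrink the current clopen set of that point so that it decides the letter.
- For $O\in\mathcal O$ and a tuple of points, one for each coordinate, check whether the product of their current clopen sets meets $O$. If it does, shrink them so that the product lies in $O$.

This gives density and $(*)$. The possible indices $Y$ are c.e. in $V'$, and each $O\in\mathcal O$ is the union of a $V'$-c.e. family of boxes. Emptiness of boxes is decidable in $0'$. So $V''$ can carry out the construction, and can decide whether $w\in O$ from the indices of the coordinates of $w$.

For $w\in M$ and $\chi\in\Phi$, write $w\Vdash\chi$ if $w\in|p_\chi|$.

**Lemma 5.5.** Every basic clause holds for $\Vdash$ at every $w\in M$. If $(\chi,j)$ is a total pair and $w\in M$, then $w'\Vdash\chi$ for some $w'\in M$ that agrees with $w$ outside coordinate $j$.

*Proof.* Suppose a basic clause fails at $w$. Since $w\in|d_i|$ for all $i$, property $(*)$ gives a box around $w$ that satisfies the hypotheses of Lemma 5.4(iii) for the corresponding rule R1. This is impossible, because $\Theta=\emptyset$.

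For the second claim, suppose $w\notin\mathsf c_j|p_\chi|$. By $(*)$ there is a box $U\ni w$ disjoint from this set. We may assume that for each $i\in I$ we have $U\subseteq\llbracket a_i:d_i\rrbracket$ for some $a_i\in V(d_i)$. Both properties persist when $U_j$ is replaced by $\Omega_j$. Lemma 5.4(iii) for R2 now contradicts (1).

So the set of $j$-th coordinates that put $w$ into $|p_\chi|$ is nonempty and open. It lies in $D_j$ by (2), and hence it meets $M_j$. ∎

**Lemma 5.6.** There are a structure $\mathfrak M$ and surjections $\nu_i:M_i\to\mathfrak M$ such that
$$w\Vdash\chi\iff\mathfrak M\models\chi[\nu_1(w_1),\dots,\nu_k(w_k)]$$
for all $w\in M$ and all $\chi\in\Phi$ that use only $x_1,\dots,x_{k-3}$. In particular, $\mathfrak M\models\sigma$.

*Proof.* For $i\ne j$, call $v\in M_i$ and $v'\in M_j$ *linked* if $w\Vdash x_i=x_j$ for tuples $w$ with these coordinates. By Lemma 5.5, linking is symmetric, it is transitive on triples from three distinct coordinates, and every point is linked to some point in each other coordinate.

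Suppose $v,v'\in M_i$ have a common link in $M_j$. By transitivity they have the same links in $M_l$ for every $l\notin\{i,j\}$. In particular they have a common link in such an $M_l$. Exchanging $j$ and $l$ shows that they have the same links in $M_j$ as well.

It follows that "linked, or in the same coordinate with the same links" is an equivalence relation on the disjoint union of the $M_i$. Each class meets every $M_i$. Let the classes be the elements of $\mathfrak M$, and let the $\nu_i$ be the quotient maps. We call $\nu_i(v)$ the *value* of $v$. Then $w\Vdash x_i=x_j$ iff $w_i$ and $w_j$ have the same value.

Write $y_1,y_2,y_3$ for the last three variables. For a relation symbol $R$ of arity $r$ and indices $i_1,\dots,i_r\le k-3$, the basic clauses give
$$w\Vdash R(x_{i_1},\dots,x_{i_r})\iff w\Vdash R(y_1,\dots,y_r)\tag{4}$$
whenever $x_{i_s}$ and $y_s$ have the same value at $w$ for each $s$. The left side does not depend on the last three coordinates. Taking $i_s=s$, we see that the right side depends only on the values of $y_1,\dots,y_r$. Use it to define $R^{\mathfrak M}$. Then (4) proves the lemma for atomic formulas.

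The induction steps for $\neg$ and $\wedge$ follow from the basic clauses. Suppose $w\Vdash\exists x_j\xi$. Lemma 5.5 lets us change coordinate $j$ to get $w'\Vdash\neg((\exists x_j\xi)\wedge\neg\xi)$. Since also $w'\Vdash\exists x_j\xi$, we get $w'\Vdash\xi$. Conversely, if $w'\Vdash\xi$ for some $w'$ agreeing with $w$ outside $j$, the clause $\xi\Rightarrow\exists x_j\xi$ gives $w\Vdash\exists x_j\xi$. As $\nu_j$ is surjective, this completes the induction.

Finally, the clause $(\ \Rightarrow\sigma)$ gives $\mathfrak M\models\sigma$. ∎

### 5.4 Computing with names

For $i\in\{1,2\}$, an *$i$-name* is a number $a\in V(d_i)$ with $(a:d_i)_i\ne\emptyset$. The *points* of the name are the elements of $M_i\cap(a:d_i)_i$. Every name has a point, and every element of $M_i$ is a point of some name.

Given names for the free variables of a test $\chi$, call R4 with these parameters. By Lemma 5.4(iii), the box they determine lies in $|p_\chi|$ or in $|p_{\neg\chi}|$, according to the disjunct selected. So the truth value of $\chi$ is the same for all points of these names, and the call computes it.

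All points of one name have the same value. To see this, take a point $v$ of the name, a linked point $v'$ in the other of the coordinates $1,2$, and a name having $v'$ as a point. The test $x_1=x_2$ is true for the pair formed by $v$ and $v'$. So it is true for all pairs of points of the two names.

Thus each name denotes one element of $\mathfrak M$, every element has both a 1-name and a 2-name, and **tests are computable from names**.

We have no algorithm that recognizes names. The next lemma nevertheless produces them.

**Lemma 5.7.** Let $(\chi,j)$ be a functional pair. From $h$ and an $i$-name $a_i$ for each $i\in I$, one can compute a $j$-name for the corresponding function value in $\mathfrak M$. The algorithm does not depend on $V$.

*Proof.* Recall that $I$ has at most one element. Let $v\in\mathfrak M$ be the function value. For a clopen set $Y\subseteq\Omega_j$, let $U[Y]$ be the box with side $Y$ at $j$, side $U_i=(a_i:d_i)_i$ at $i\in I$, and full sides elsewhere.

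Call $Y$ *good* if $Y\subseteq D_j$ and every point of $Y\cap M_j$ has value $v$. A finite union of good sets is good.

Call $Y$ *certified* if some call of R6 with parameters $a_i$ returns a number $a$ in the disjunct $p_\chi$ with $U[Y]\subseteq\llbracket a:p_\chi\rrbracket$. Being certified is c.e. uniformly in $h$ and the $a_i$. By Lemma 5.4(ii), the number $a$ in any certificate lies in $V(p_\chi)$.

*Claim 1. A nonempty clopen set $Y$ is good iff it is certified.*

If $Y$ is certified, then $U[Y]\subseteq|p_\chi|$. So $Y$ is good by (2) and Lemma 5.6.

If $Y$ is good, then Lemma 5.6 and the density of the $M_i$ show that $|p_\chi|$ is dense in $U[Y]$. Here we use that $|p_\chi|$ depends only on the coordinates in $I\cup\{j\}$. By (3), the open set $|q_\chi|$ therefore misses $U[Y]$. Lemma 5.4(iii) for R6 shows that $Y$ is certified.

*Claim 2. There are a certified $Y$ and a number $a'$ with $Y\cup(a':g_j)_j=\Omega_j$.*

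Write $Y_m=(m:p_\chi)_j$. Define a partial computable function $\lambda$ by acting on whichever of the following is discovered first.

- If $Y_m$ is empty or certified, put $\lambda(m)=j$.
- If $i\in I$ and $U_i\cap(m:p_\chi)_i=\emptyset$, put $\lambda(m)=i$.

We check that $\lambda$ is defined at every $m\in V(p_\chi)$. We may assume that $Y_m$ is nonempty and that $U_i$ meets $(m:p_\chi)_i$ for $i\in I$. Choose $w_i\in M_i$ in that intersection. By (2), $Y_m\subseteq D_j$. Every $w_j\in Y_m\cap M_j$ satisfies $\chi$ together with $w_i$, and so has value $v$. Thus $Y_m$ is good, and it is certified by Claim 1.

By Lemma 5.4(i), the call of R2 for $(\chi,j)$ with parameters $a_i$ and function $\lambda$ halts, say in $s$ steps. Let $Y$ be the union of the finitely many sets $Y_m$ with $\lambda_s(m)=j$. By Claim 1, $Y$ is good.

For this call, $E_j$ names $\Omega_j\setminus Y$. For $i\in I$, the formula $E_i$ names $U_i$. Every other $E_i$ names $\Omega_i$. So the call cannot select $\neg u_i$ with $i\ne j$. If it selects $\neg u_j$, then $Y=\Omega_j$. If it returns $a'$ in $g_j$, then $\Omega_j\setminus Y\subseteq(a':g_j)_j$.

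In both events $Y\cup(a':g_j)_j=\Omega_j$ for some $a'$. By (1), $Y$ is nonempty, so it is certified by Claim 1. This proves Claim 2.

The algorithm searches for any $Y$ and $a'$ as in Claim 2, together with a certificate for $Y$. These conditions are c.e., so the search halts. The set $Y$ it finds is nonempty by (1), and hence good. The certificate supplies $a\in V(p_\chi)$ with $U[Y]\subseteq\llbracket a:p_\chi\rrbracket$.

Now call the rule R3 for $\chi$ and $j$ with parameter $a$. By Lemma 5.4(iii), it returns $a''\in V(d_j)$ with $Y\subseteq(a'':d_j)_j$. This is a $j$-name for $v$. ∎

### 5.5 The model is standard

The three functional pairs let us name $0$ in coordinate 1, copy a value from coordinate 1 to coordinate 2, and pass from coordinate 2 to the successor in coordinate 1. So by Lemma 5.7 we can compute, uniformly in $h$, a sequence $N_0,N_1,\dots$ in which $N_m$ is a 1-name for the standard element $m$.

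Suppose $\mathfrak M$ has a nonstandard element $v$, and fix a 2-name for it. Since tests are computable from names, the set
$$\{m\in\mathbb N:\mathfrak M\models\rho(m,v)\}$$
is computable. It contains $A_0$, by $\Delta_0$ absoluteness and the disjointness of $A_0$ and $A_1$. It misses $A_1$: if $m\in A_1$, any $z$ satisfying $\delta_0(m,z)$ in $\mathfrak M$ is nonstandard, and so lies above a standard witness for $\delta_1$. This contradicts computable inseparability.

So $\mathfrak M$ is isomorphic to the standard model given by a case $(X,n,b)$. We check the three assertions of Proposition 5.3.

- We have $m\in X$ iff $w\Vdash X(x_1)$, where $w_1$ is the point $w_{1,(N_m:d_1)}$. Hence $X\le_TV''$.
- Let $\iota(h)$ be the result of computing $N_0,N_1,\dots$ and returning the first $m$ for which $N_m$ passes the test $x_1=\mathsf n$. This is a partial computable function of $h$ alone, and $\iota(h)=n$.
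- The sentence $W_b$ is false in $\mathfrak M$, so $|p_{W_b}|\ne\Omega$. Since $p_{W_b}$ has empty support, this means $V(p_{W_b})=\emptyset$.

This proves Proposition 5.3 and completes the proof of Theorem C. ∎

## 6. Proofs of Theorem A and Corollary B

An *$l$-solver* for $\theta$ is a program that solves every case in which $X$ has level $l$. By Theorem C, $\alpha$ turns an $(l+c)$-realizer into an $l$-solver, and $\beta$ turns an $(l+2)$-solver into an $l$-realizer. Theorem C and Lemma 2.1 therefore give the following.

| | holds iff |
|---|---|
| $\varphi_\theta\in L_{\rm abs}$ | one program solves all cases |
| $\varphi_\theta\in L_{\rm un}$ | one program is an $l$-solver for every $l$ |
| $\varphi_\theta\in L_{\rm eff}$ | an $l$-solver can be computed from $l$ |
| $\varphi_\theta\in L_{\rm irr}$ | an $l$-solver exists for every $l$ |

Suppose $\theta=\theta(X)$ does not mention $n$ or $b$. Any $X$ satisfying $\theta$ gives the cases $(X,0,0)$ and $(X,0,1)$, and no program solves both. Hence
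$$\varphi_\theta\in L_{\rm abs}\iff\text{no }X\text{ satisfies }\theta,\tag{5}$$
$$\varphi_\theta\in L_{\rm irr}\iff\text{no arithmetical }X\text{ satisfies }\theta.\tag{6}$$

### Proof of Theorem A

**Part 1.** For an arithmetical sentence $\tau$, take $\theta=\neg\tau$. If $\tau$ is true, then $\varphi_\theta\in L_{\rm abs}$ by (5). If $\tau$ is false, then $\varphi_\theta\notin L_{\rm irr}$ by (6).

**Upper bounds in parts 2–4.** The condition $\exists e\,\forall V\,(e\in V(\varphi))$ is $\Pi^1_1$. The statement "$e$ is an $l$-realizer of $\varphi$" is an arithmetical formula in $e$, computable from $l$ and $\varphi$. The oracle $0^{(\omega)}$ decides arithmetical sentences. Lemma 2.1 now gives the other three bounds.

**Part 2.** Hardness is immediate from (5).

For the remaining parts, write $0^{(\omega)}=\{\langle i,m\rangle:m\in0^{(i)}\}$. Let $J(X,l)$ be the arithmetical formula saying that column $0$ of $X$ is empty, column $i+1$ is the jump of column $i$ for each $i<l$, and all later columns are empty. Its unique solution has degree $0^{(l)}$.

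Let $P_i$ be the domain of the $i$-th oracle machine with oracle $0^{(\omega)}$. Let $\eta_i(X,m)$ say that, for some $l$, $J(X,l)$ holds and machine $i$ halts on $m$ with oracle $X$, querying only columns $0,\dots,l$. Then $m\in P_i$ iff some $X$ satisfies $\eta_i(X,m)$, and every such $X$ is arithmetical.

**Part 4.** Given $i$ and $m$, take $\theta(X)=\eta_i(X,m)$. By (6), $\varphi_\theta\in L_{\rm irr}$ iff $m\notin P_i$. This condition is $\Pi^0_1(0^{(\omega)})$-complete.

**Part 3.** The set $\{i:P_i\text{ is finite}\}$ is $\Sigma^0_2(0^{(\omega)})$-complete. Given $i$, take
$$\theta(X,n,b):\quad \bigl(\exists m\ge n\ \eta_i(X,m)\bigr)\wedge\bigl(b=1\leftrightarrow n\in0''\bigr).$$
If $P_i$ is finite, only finitely many $n$ occur in cases. A finite table solves them all, so $\varphi_\theta\in L_{\rm abs}$.

If $P_i$ is infinite, every $n$ occurs in a case of some level. Suppose $(a_l)$ were a computable sequence of $l$-solvers. For each $n$, the value $a_l\cdot n$ would be the correct bit of $0''$ for all large $l$. So
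$$n\notin0''\iff\exists l_0\,\forall l\ge l_0\ (a_l\cdot n\text{ does not halt with value }1).$$
This would make the complement of $0''$ a $\Sigma^0_2$ set, which it is not. Hence $\varphi_\theta\notin L_{\rm eff}$. This proves hardness for both $L_{\rm un}$ and $L_{\rm eff}$.

**Part 5.** Parts 2–4 give $L_{\rm abs}\ne L_{\rm un}$ and $L_{\rm eff}\ne L_{\rm irr}$. For the middle inclusion, let $\theta(X,n,b)$ say that one of the following holds:

- $b=0$ and $n\cdot n$ diverges;
- $b=1$ and, for some $s$, $n\cdot n$ halts in exactly $s$ steps and $J(X,s)$ holds.

If $X$ has level $l$ and $J(X,s)$ holds, then $s\le l$. So the program that returns $1$ if $n\cdot n$ halts within $l$ steps, and $0$ otherwise, is an $l$-solver. A single solver for all levels would decide the halting problem. Hence $\varphi_\theta\in L_{\rm eff}\setminus L_{\rm un}$. ∎

### Proof of Corollary B

**Part 1.** The set $\Lambda(T)$ is arithmetical and is contained in $L_{\rm irr}$. By Theorem A(1), it cannot contain $L_{\rm abs}$.

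**Part 2.** We use these standard facts [T, §§1.10, 3.2]:

- the theorems of $\mathsf{MA}$ are realizable;
- for each formula $A$, $\mathsf{MA}$ proves that $A$ holds iff $A$ has a realizer;
- over $\mathsf{HA}+\mathsf{MP}$, the formula "$e$ realizes $A$" is equivalent to a negative formula;
- $\mathsf{PA}$ is conservative over $\mathsf{HA}$ for negative formulas.

Let $\tau$ be a $\Sigma^0_1$ sentence, and put $\theta=\neg\tau$. If $\tau$ is false, then $\varphi_\theta\notin L_{\rm irr}$, so $\varphi_\theta\notin\Lambda(\mathsf{MA})$.

If $\tau$ is true, then $\mathsf{PA}^-\vdash\tau$, so $\sigma$ is refutable in first-order logic. For this fixed $\theta$, the proofs of Lemmas 5.1, 5.2 and 5.4–5.6 go through in $\mathsf{ACA}_0$. They use propositional completeness, one recursion computable in $V''$, and an induction over the fixed finite set $\Phi$. Since $\sigma$ has no model, $\mathsf{ACA}_0$ proves that $\gamma(h)$ is defined and lies in $V(G)$ whenever $h\in V(H)$.

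Thus $\mathsf{ACA}_0$ proves that a specific number lies in $V(\varphi_\theta)$ for every $V$. As $\mathsf{ACA}_0$ is conservative over $\mathsf{PA}$, each arithmetical instance of $\varphi_\theta$ has a specific realizer provably in $\mathsf{PA}$. By the facts above, $\mathsf{MA}$ proves each instance.

So $\varphi_\theta\in\Lambda(\mathsf{MA})$ iff $\tau$ is true, and $\Lambda(\mathsf{MA})$ is undecidable. ∎
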